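\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\bm}{\mathbf{m}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Singular points and limits of poles]
{Singular points and limits of poles of row sequences of Hermite-Pad\'e approximants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Montessus de Ballore Theorem, Fabry Theorem, Gonchar's conjecture, Hermite-Pad\'e approximation, Poincar\'e recurrences}

\subjclass[2020]{Primary 41A21, 41A28; Secondary 30B40, 41A25, 41A27}

\begin{abstract}
We extend the Montessus de Ballore type theorems of Cacoq, de la Calle Ysern, and L\'opez Lagomasino to row sequences of Hermite-Pad\'e approximants whose denominators converge at an arbitrary speed. Every nonzero limit of their zeros is a system singularity, as L\'opez Lagomasino conjectured, and we find exact rates for each limit point and each component. For incomplete Pad\'e approximants we give a sharp bound on the number of poles that may converge without being accounted for by singularities, assuming nothing about the remaining poles. This proves Gonchar's conjecture that the nonzero limit of a single pole in a row of the Pad\'e table is a singular point. We show that the corresponding statement for systems is false.
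\end{abstract}

\maketitle

\section{Introduction}

Consider a power series
\[
f(z)=\sum_{n=0}^\infty \phi_nz^n,\qquad \phi_n\in\mathbb{C},
\]
convergent or not. We write $[f]_n=\phi_n$, and $R_0(f)$ is the radius of convergence. The largest disk about the origin into which $f$ continues meromorphically with at most $m$ poles is $D_m(f)$. Its radius is $R_m(f)$, taken to be zero if $R_0(f)=0$. Zeros and poles are always counted with multiplicity.

Two classical results connect the singularities of $f$ with the rows of its Pad\'e table. By the theorem of Montessus de Ballore \cite{Mon}, if $D_m(f)$ contains exactly $m$ poles, then the poles of the $m$th row converge to them. By Fabry's theorem \cite{Fab}, if the pole $\phi_n/\phi_{n+1}$ of the first row tends to $a\ne0$, then $R_0(f)=|a|$ and $a$ is a singular point. We study both phenomena for systems of series.

\begin{defi}\label{defHP}
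Let $\bff=(f_1,\dots,f_d)$ be a system of formal power series, $\bm=(m_1,\dots,m_d)\in\mathbb{Z}_+^d\setminus\{\mathbf{0}\}$, and $|\bm|=m_1+\dots+m_d$. For each $n\ge|\bm|$ choose polynomials $Q_{n,\bm}\not\equiv0$ and $P_{n,\bm,k}$, $k=1,\dots,d$, with
\begin{itemize}
\item[a.1)] $\deg Q_{n,\bm}\le|\bm|,\quad \deg P_{n,\bm,k}\le n-m_k$,
\item[a.2)] $Q_{n,\bm}f_k-P_{n,\bm,k}=O(z^{n+1})$.
\end{itemize}
The functions $R_{n,\bm,k}=P_{n,\bm,k}/Q_{n,\bm}$ form an $(n,\bm)$ Hermite-Pad\'e approximant of $\bff$. For $d=1$ we get the Pad\'e approximant $\pi_{n,m}$.
\end{defi}

We do not cancel common factors. Cancellation only removes zeros, so any zeros of the reduced denominators that converge are also convergent zeros of $Q_{n,\bm}$. The following notions come from \cite{CCL2} and \cite{Lop}.

\begin{defi}\label{defsystem}
Let $V$ be the space of combinations $\sum_k p_kf_k$, where $p_k$ is a polynomial of degree less than $m_k$ (and $p_k\equiv0$ if $m_k=0$). The system is polynomially independent if no such combination is a polynomial unless all the $p_k$ vanish.

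A point $\xi\neq0$ is a system singularity if some element of $V$ is holomorphic in $|z|<|\xi|$ and singular at $\xi$.

For $s\ge1$, let $\rho_s(\xi)$ be the supremum of the $r>|\xi|$ such that, for each $i=1,\dots,s$, some element of $V$ is holomorphic in $|z|<r$ apart from a pole of exact order $i$ at $\xi$. If there is no such $r$, put $\rho_s(\xi)=|\xi|$. We call $\xi$ a system pole of order $\tau\geq 1$ if $\tau$ is the largest integer with $\rho_\tau(\xi)>|\xi|$.
\end{defi}

Graves-Morris and Saff \cite{GS} extended the theorem of Montessus de Ballore to systems. Their result was refined by Cacoq, de la Calle Ysern, and L\'opez Lagomasino \cite[Theorem 4.4]{CCL1}, who attached to each $f_k$ a disk $D^*_{|\bm|}(f_k)$. Assuming that $\bff$ has exactly $|\bm|$ poles in these disks, they found the exact rate of convergence of $R_{n,\bm,k}$ and a geometric upper bound for that of $Q_{n,\bm}$. In \cite{CCL2} the same authors settled the case of geometric convergence.

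\vspace{0.2cm}
\noindent{\bf Cacoq/de la Calle Ysern/L\'opez Lagomasino Theorem.} {\em The series $f_k$ converge near the origin and $\bff$ has exactly $|\bm|$ system poles if and only if the monic denominators $Q_{n,\bm}$ are unique for large $n$ and tend geometrically to a polynomial $Q$ of degree $|\bm|$ with $Q(0)\ne0$. In that case the zeros of $Q$ are the system poles and, if $\tau(\xi)$ is the order of $\xi$,}
\begin{equation}\label{ratecc}
\limsup_{n\to\infty}\|Q_{n,\bm}-Q\|^{1/n}=\max_{Q(\xi)=0}\frac{|\xi|}{\rho_{\tau(\xi)}(\xi)}.
\end{equation}

Here $\|\cdot\|$ is the coefficient norm. Less is known without a geometric rate. Suppose only that
\begin{equation}\label{allconv}
\lim_{n\to\infty}Q_{n,\bm}=Q,\qquad \deg Q=|\bm|,\qquad Q(0)\ne0.
\end{equation}
For $d=1$, Suetin \cite{Sue2} proved that all the zeros of $Q$ are singular points. For systems, the following is the first assertion of the conjecture in \cite{Lop}.

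\vspace{0.2cm}
\noindent{\bf L\'opez Lagomasino's Conjecture.} {\em If the denominators are unique for large $n$ and \eqref{allconv} holds, then every zero of $Q$ is a system singularity.}
\vspace{0.2cm}

A theorem of Buslaev \cite{Bus} shows that each nonzero element of $V$ is singular at some zero of $Q$ on its circle of convergence. L\'opez Lagomasino and Zaldivar Gerpe \cite{LZ2} proved the conjecture when the zeros of $Q_{n,\bm}$ converge geometrically on every circle about the origin that carries more than one zero of $Q$.

When only some of the zeros converge, the problem goes back to Gonchar \cite{Gon}, who solved it for $d=1$ under a geometric rate.

\vspace{0.2cm}
\noindent{\bf Gonchar's Conjecture.} {\em If a pole of $\pi_{n,m}$ tends to $a\neq0$ as $n\to\infty$, then $R_{m-1}(f)\ge|a|$ and $a$ is a singular point of $f$.}
\vspace{0.2cm}

Related results are in \cite{Sue1}, \cite{VPS}, and \cite{Sue2}. The statement is recorded in \cite{LZ1} as open unless \eqref{allconv} holds, and we know of no later solution. Two versions of it for systems, C1) and C2), are proposed in \cite{LZ1}.

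The purpose of this paper is to remove the polar and geometric hypotheses from the theorems of \cite{CCL1} and \cite{CCL2}, and to prove both conjectures displayed above. Section \ref{local} contains the new tool, an inequality that holds at once for all the members of a finite-dimensional space of power series with a common regular point. In Section \ref{incomplete} we apply it to incomplete Pad\'e approximants and obtain Gonchar's Conjecture, with multiplicities (Theorem \ref{spurious} and Corollary \ref{gonchar}). Section \ref{simultaneous} is devoted to our main Theorem \ref{main}, which contains L\'opez Lagomasino's Conjecture and gives exact rates point by point. The examples in Section \ref{examples} show that C1) and C2) are false for $d=2$ and that Theorem \ref{spurious} is sharp.

\section{Local norms and regular points}\label{local}

We identify a sequence $y=(y_n)_{n\in\mathbb{Z}}$ with the formal series $\sum y_nz^n$, so that multiplication by $z$ is the shift. For a power series, $y_n=0$ when $n<0$. Given $\kappa>0$ and $x\in\mathbb{R}$, put
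\[
\|y\|_x=\Big(\sum_{n\in\mathbb{Z}}|y_n|^2e^{-2\kappa|n-x|}\Big)^{1/2}.
\]
Then
\begin{equation}\label{shift}
e^{-\kappa}\|y\|_x\le\|zy\|_x\le e^{\kappa}\|y\|_x,\qquad \|y\|_x\le e^{\kappa|x-x'|}\|y\|_{x'}.
\end{equation}
The letters $C$ and $c$ stand for positive constants that may change from line to line. They may depend on fixed parameters such as $\kappa$, but not on the running indices $n,N,x,j,k$.

\begin{lem}\label{elementary}
Let $q$ be a polynomial of degree $\ell$, $x\in\mathbb{Z}$, and $\|y\|_x<\infty$. Then $\|y\|_x\le C\|qy\|_x$, with $C=C(q,\kappa)$, in each of the following cases:
\begin{itemize}
\item[a)] $q$ has no zero in $e^{-\kappa}\le|z|\le e^{\kappa}$;
\item[b)] all the zeros of $q$ have modulus one and $y_x=\dots=y_{x+\ell-1}=0$.
\end{itemize}
\end{lem}

\begin{proof}
Part a) follows from \eqref{shift}, one linear factor at a time. For b), let $|b|=1$, $v=(z-b)y$, and $y_j=0$. Then $|y_n|\le\sum|v_i|$, the sum running over the $i$ between $j$ and $n$. Hence
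\[
|y_n|e^{-\kappa|n-j|}\le\sum_i|v_i|e^{-\kappa|i-j|}e^{-\kappa|n-i|},
\]
and Young's inequality gives $\|y\|_j\le C\|v\|_j$. Take $j=x+\ell-1$. Since $v$ vanishes at $x+1,\dots,x+\ell-1$, the step can be repeated $\ell$ times.
\end{proof}

We need the matrix form of a classical factorization theorem, see \cite{Ros} or \cite{EJL}.

\vspace{0.2cm}
\noindent{\bf Fej\'er-Riesz Theorem.} {\em A matrix trigonometric polynomial that is positive definite at every point of the unit circle can be written there as $A^*A$, where $A$ is a matrix polynomial invertible at every point of the closed unit disk.}
\vspace{0.2cm}

For functions on the real line, set
\[
\langle F,G\rangle_x=\int_{\mathbb{R}}F(s)\overline{G(s)}\,e^{-2\kappa|s-x|}\,ds.
\]
Local Bernstein inequalities valid at most places for a single function are familiar from \cite{Kov}. In the next lemma the exceptional set is the same for a whole space of functions.

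\begin{lem}\label{bernstein}
Let $\mathcal{E}$ be an $\ell$-dimensional space of $T$-periodic trigonometric polynomials $\sum_{|\omega|\le\tau}c_\omega e^{i\omega s}$, and let $\kappa,\varepsilon>0$. For all $x\in[0,T]$ outside a set of measure at most $4\ell\kappa^2T/\varepsilon^2$,
\[
\langle F',F'\rangle_x\le(\tau+\varepsilon+\kappa)^2\langle F,F\rangle_x\qquad\text{for every }F\in\mathcal{E}.
\]
\end{lem}

\begin{proof}
Let $\mathcal{F}$ be the span of the elements of $\mathcal{E}$ and their derivatives. Choose a basis $F_1,\dots,F_p$ of $\mathcal{F}$, $p\le2\ell$, and write $F_{\alpha}=\sum\alpha_jF_j$ for $\alpha\in\mathbb{C}^p$. Define the Hermitian matrix $H(x)$ by $\alpha^*H(x)\alpha=\langle F_\alpha,F_\alpha\rangle_x$. It is a positive definite $T$-periodic trigonometric polynomial. Differentiating in $x$, either before or after the substitution $s\mapsto x+s$, we get
\begin{equation}\label{realpart}
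|\alpha^*H'(x)\alpha|=2|\re\langle F_\alpha',F_\alpha\rangle_x|\le2\kappa\langle F_\alpha,F_\alpha\rangle_x.
\end{equation}
By the Fej\'er-Riesz Theorem, $H=\Theta^*\Theta$ on $\mathbb{R}$, where $\Theta(z)=A(e^{2\pi iz/T})$ and $\Theta^{-1}$ is holomorphic and bounded for $\im z\ge0$.

On $\mathbb{R}$, write $M=\Theta'\Theta^{-1}=M_1+iM_2$ with $M_1,M_2$ Hermitian. Since $2M_1=(\Theta^{-1})^*H'\Theta^{-1}$, \eqref{realpart} shows that the operator norm of $M_1$ is at most $\kappa$. As a function of $e^{2\pi iz/T}$, the matrix $M$ is holomorphic in the closed unit disk and vanishes at the origin. Thus $\int_0^T\tr M^2\,dx=0$, and taking real parts,
\[
\int_0^T\tr M_2^2\,dx=\int_0^T\tr M_1^2\,dx\le2\ell\kappa^2T.
\]
So the norm of $M_2(x)$ is at most $\varepsilon$ outside a set of measure at most $2\ell\kappa^2T/\varepsilon^2$.

Fix $v\in\mathbb{C}^p$ and put $\alpha(z)=\Theta(z)^{-1}v$. The function
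\[
\Phi(z)=e^{i\tau z}F_{\alpha(z)}(z+\cdot),
\]
with values in $L^2(e^{-2\kappa|s|}ds)$, is holomorphic and bounded for $\im z\ge0$. Its norm equals $|v|$ on the real axis. By the Phragm\'en-Lindel\"of principle the norm is at most $|v|$ in the upper half-plane, so the derivative of $\|\Phi(x+iy)\|^2$ with respect to $y$ is nonpositive at $y=0$. That is, $\im\langle\Phi'(x),\Phi(x)\rangle\ge0$. Now $\alpha'=-\Theta^{-1}Mv$, whence $\langle F_{\alpha'},F_\alpha\rangle_x=-v^*Mv$. With $F=F_{\alpha(x)}$ we obtain
\[
\tau|v|^2+\im\langle F',F\rangle_x-v^*M_2(x)v\ge0,\qquad |v|^2=\langle F,F\rangle_x.
\]
As $v$ varies, $F$ runs over $\mathcal{F}$. Hence, off the exceptional set, $\im\langle F',F\rangle_x\ge-(\tau+\varepsilon)\langle F,F\rangle_x$ for all $F\in\mathcal{F}$. The same argument for the complex conjugate space gives the corresponding upper bound, off a second set obeying the same measure estimate.

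For the remaining $x$, the form $\langle F',G\rangle_x$ on $\mathcal{F}$ can be written as $h_1+ih_2$, where the Hermitian forms $h_1$ and $h_2$ have norms at most $\kappa$ and $\tau+\varepsilon$. Therefore
\[
|\langle F',G\rangle_x|\le(\tau+\varepsilon+\kappa)\langle F,F\rangle_x^{1/2}\langle G,G\rangle_x^{1/2}.
\]
Take $F\in\mathcal{E}$ and $G=F'$.
\end{proof}

\begin{propo}\label{key}
Let $a_1,\dots,a_p$ be points of the unit circle. For each $i$, let $W_i$ be a finite-dimensional space, with a norm $|\cdot|$, of power series that converge in the unit disk and are regular at $a_i$. For every sufficiently small $\kappa>0$ there is a constant $C_0$ with the following property. For each large $N$ there is an integer $x\in[2N,3N]$ such that
\begin{equation}\label{keyineq}
\|w\|_x\le C_0\|(z-a_i)w\|_x+e^{-\kappa N/2}|w|,\qquad w\in W_i,\quad i=1,\dots,p.
\end{equation}
\end{propo}

\begin{proof}
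Consider one space $W=W_i$ and rotate the variable so that $a_i=1$. We shall prove that
\begin{equation}\label{keyreal}
\|w\|_x\le C\|(z-1)w\|_x+Ce^{-3\kappa N/4}|w|,\qquad w\in W,
\end{equation}
for all real $x\in[2N,3N]$ outside a set of measure at most $C'\kappa^2N$, where $C'$ does not depend on $\kappa$. For small $\kappa$ the $p$ exceptional sets do not cover $[2N,3N]$. By \eqref{shift} we may then replace $x$ by its integer part, and \eqref{keyineq} follows.

We first approximate the coefficients $w_n$ of $w$ by values of a trigonometric polynomial, using the classical fact that Euler means converge geometrically near a regular point. Choose $0<\delta<1/2$ so that all $w\in W$ are holomorphic in $\{|t|<1\}\cup\{|t-1|<2\delta\}$. Let $\Gamma$ be the boundary of $\{|t|<\rho\}\cup\{|t-1|<\delta\}$. Since $|1+1/t|<2$ for $|t|\ge1$, $t\ne1$, we can fix $\rho<1$, $\theta<1$, and $0<\delta'<\delta/2$ such that $|1+z/t|\le2\theta$ for $t\in\Gamma$ and $|z-1|\le\delta'$. Put
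\[
E_L(z)=2^{-L}\sum_{j=0}^L\binom Lj\sum_{n<j}w_nz^n.
\]
Cauchy's formula gives
\[
w(z)-E_L(z)=\frac1{2\pi i}\int_\Gamma\Big(\frac{1+z/t}{2}\Big)^L\frac{w(t)\,dt}{t-z},\qquad|z-1|\le\delta'.
\]
Set $T=16N$. The polynomial $U=E_T-E_N$ has degree less than $T$, and $|U(z)|\le C\theta^N|w|$ for $|z-1|\le\delta'$. If $X_L$ is a binomial random variable with parameters $L$ and $1/2$, the coefficients of $U$ are
\[
U_n=w_n\big(\Pr(X_T>n)-\Pr(X_N>n)\big).
\]
Thus $|U_n|\le|w_n|$ for all $n$. Moreover, $|U_n-w_n|\le e^{-N}|w_n|$ for $N\le n\le4N$, because $\Pr(X_T\le4N)\le2^{4N}(3/4)^{16N}\le e^{-N}$.

Let $\tau=\pi-\delta'$ and
\[
F_w(s)=\frac1T\sum_{\omega\in(2\pi/T)\mathbb{Z},\ |\omega|\le\tau}U(-e^{-i\omega})\,e^{i\omega s},\qquad u_n=(-1)^nF_w(n).
\]
The function $F_w$ depends linearly on $w$, and $u$ is $T$-periodic. If the sum were extended over all the frequencies in $(-\pi,\pi]$, discrete Fourier inversion would give $u_n=U_n$ for $0\le n<T$. The omitted terms involve only points with $|z-1|\le\delta'$, so $|u_n-U_n|\le C\theta^N|w|$ for these $n$.

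Let $\kappa<\min\{1/2,\log(1/\theta)\}$. We have $|w_n|\le Ce^{\kappa n/64}|w|$. Hence $|u_n-w_n|\le Ce^{-\kappa N}|w|$ on $[N,4N]$, and $|u_n|\le Ce^{\kappa N/4}|w|$ for all $n$. Indices outside $[N,4N]$ are at distance at least $N$ from $[2N,3N]$. Consequently,
\begin{equation}\label{approx}
\|u-w\|_x\le Ce^{-3\kappa N/4}|w|,\qquad 2N\le x\le3N.
\end{equation}

Apply Lemma \ref{bernstein} to $\{F_w:w\in W\}$ with $\varepsilon=\delta'/2$. The exceptional set has measure at most $C'\kappa^2N$. Take $x$ outside it, let $\kappa\le\delta'/8$, and put $G(s)=F_w(s)e^{-\kappa|s-x|}$. In the norm of $L^2(\mathbb{R})$,
\[
\|G'\|_2\le(\tau+\varepsilon+2\kappa)\|G\|_2\le\beta\|G\|_2,\qquad\beta=\pi-\delta'/4.
\]
A function $\varphi$ on an interval of length one with opposite values at the endpoints satisfies Wirtinger's inequality $\pi\|\varphi\|_2\le\|\varphi'\|_2$. We apply it on each $[n-1,n]$ to $G-\frac12(G(n-1)+G(n))$ and get
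\[
\Big(1-\frac\beta\pi\Big)\|G\|_2\le\frac12\Big(\sum_n|G(n-1)+G(n)|^2\Big)^{1/2}.
\]
The right side is at most $\frac12\|(z-1)u\|_x+\frac12(e^\kappa-1)\|u\|_x$. On the other hand, $|G(n)|\le\int_n^{n+1}(|G|+|G'|)$ gives $\|u\|_x\le(1+\beta)\|G\|_2$. Since $\beta$ does not depend on $\kappa$, for small $\kappa$ we conclude that $\|u\|_x\le C\|(z-1)u\|_x$. Together with \eqref{approx}, this is \eqref{keyreal}.
\end{proof}

\section{Incomplete Pad\'e approximants}\label{incomplete}

The following notion was introduced in \cite{CCL1}.

\begin{defi}
Let $f$ be a formal power series, $m\geq1$, and $0\le m^*\le m$. For each $n\ge m$ choose polynomials $P_n$ and $Q_n\not\equiv0$ with
\begin{itemize}
\item[b.1)] $\deg P_n\le n-m^*,\quad\deg Q_n\le m$,
\item[b.2)] $Q_nf-P_n=O(z^{n+1})$.
\end{itemize}
Then $R_{n,m}=P_n/Q_n$ is an incomplete Pad\'e approximant of type $(n,m,m^*)$.
\end{defi}

In this section $Q_n$ is normalized in terms of its zeros $\zeta$ by
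\begin{equation}\label{normal}
Q_n(z)=\prod_{|\zeta|\le1}(z-\zeta)\prod_{|\zeta|>1}(1-z/\zeta),
\end{equation}
so that $c\le\|Q_n\|\le C$. From b.1) and b.2),
\begin{equation}\label{tele}
P_{n+1}Q_n-P_nQ_{n+1}=Q_{n+1}(Q_nf-P_n)-Q_n(Q_{n+1}f-P_{n+1})=z^{n+1}B_n,
\end{equation}
where $B_n$ is a polynomial of degree at most $m-m^*$. Put
\[
b_n=\|B_n\|,\qquad \frac1{R^*_m(f)}=\limsup_{n\to\infty}b_n^{1/n},\qquad D_m^*(f)=\{|z|<R_m^*(f)\}.
\]
This is the disk of \cite{CCL1}, since cancelling common factors changes $b_n$ only by bounded factors.

For $a\neq0$, let $\lambda(a)$ be the number of zeros attracted by $a$. That is, $\lambda(a)$ is the largest integer such that every neighborhood of $a$ contains at least that many zeros of $Q_n$ for all large $n$. We use Theorems 3.4 and 3.5 of \cite{CCL1} in the following form.

\begin{lem}\label{known}
If $R_m^*(f)>0$, then $R_0(f)>0$, $D_{m^*}(f)\subset D_m^*(f)\subset D_m(f)$, and $R_{n,m}\to f$ in one-dimensional Hausdorff content on compact subsets of $D_m^*(f)$. If $a\in D^*_m(f)$ is a pole of $f$ of order $\tau$, then $\lambda(a)\ge\tau$.
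\end{lem}

Arcs have positive content. Therefore, if $R_{n,m}$ converges uniformly on a circle in $D_m^*(f)$ that is free of poles of $f$, then the limit is $f$.

We measure the singularity of $f$ at $a\ne0$ by a number $\nu(a)$. If $|a|>R_m^*(f)$, put $\nu(a)=0$. If $|a|\le R_m^*(f)$ and $f$ continues meromorphically from $D_m^*(f)$ to a neighborhood of $a$, let $\nu(a)$ be the order of the pole at $a$, which is zero at a regular point. At the remaining points of the boundary of $D_m^*(f)$, put $\nu(a)=\infty$.

\begin{lem}\label{circles}
Let $a\in\mathbb{C}$ and $0<r_1<r_2$. For any integers $k,x\geq m$ there is a circle $\gamma$ with center $a$ and radius in $[r_1,r_2]$ on which
\begin{equation}\label{lower}
|Q_j(z)|\ge c\,(1+\min\{|j-k|,|j-x|\})^{-2m},\qquad j\ge m.
\end{equation}
In particular, $|R_{m,m}|\le C(1+k)^{2m}$ on $\gamma$. Moreover, if $z\in\gamma$ and $b_j|z|^j\le Me^{-\varepsilon|j-k|}$ for all $j$ in a set $J$, with $\varepsilon>0$ fixed, then
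\[
\sum_{j\in J}|R_{j+1,m}(z)-R_{j,m}(z)|\le CM.
\]
\end{lem}

\begin{proof}
For each $j$ and each zero $\zeta$ of $Q_j$, discard the radii within distance $\delta(1+\min\{|j-k|,|j-x|\})^{-2}$ of $|\zeta-a|$. Their total length is at most $16m\delta$, which is less than $r_2-r_1$ for small $\delta$. For any remaining radius, \eqref{normal} gives \eqref{lower}. The last assertion follows from \eqref{tele} and the convergence of $\sum_i(1+|i|)^{4m}e^{-\varepsilon|i|}$.
\end{proof}

The idea that superfluous limits of poles must attract zeros of $B_n$, along indices where $b_n$ is relatively large, appears in \cite[Section 2]{Lop}, which adapts the method of \cite{Sue2}. We use it in the following form.

\begin{lem}\label{vanishing}
Let $a\ne0$, $\nu\in\mathbb{Z}_+$, and $0<r<|a|/2$. Suppose that $b_k\neq0$ and $B_k/b_k\to B$ along a sequence of indices $k\to\infty$. Suppose that for each such $k$ there are a circle $\gamma$, with center $a$ and radius in $[r,2r]$, and a function $h$ such that $(z-a)^\nu h$ is holomorphic on and inside $\gamma$ and
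\begin{equation}\label{control}
|Q_k|,\,|Q_{k+1}|\ge c,\qquad |R_{k,m}-h|\le Cb_k|z|^k\qquad\text{on }\gamma.
\end{equation}
Then $B$ vanishes at $a$ to order at least $\lambda(a)-\nu$.
\end{lem}

\begin{proof}
By \eqref{tele}, $|R_{k+1,m}-h|\le Cb_k|z|^k$ on $\gamma$ as well. By the maximum principle, the holomorphic functions
\[
u_k=\frac{(z-a)^\nu(P_k-Q_kh)}{b_kz^k},\qquad v_k=\frac{(z-a)^\nu(P_{k+1}-Q_{k+1}h)}{b_kz^k}
\]
are uniformly bounded in $|z-a|<r$. They satisfy
\[
Q_kv_k-Q_{k+1}u_k=(z-a)^\nu zB_k/b_k.
\]
Pass to a subsequence along which $u_k,v_k,Q_k,Q_{k+1}$ converge locally uniformly. The limits of $Q_k$ and $Q_{k+1}$ vanish at $a$ to order at least $\lambda(a)$. Hence so does $(z-a)^\nu zB$.
\end{proof}

\begin{thm}\label{spurious}
Let $f$ be a formal power series that is not a rational function with fewer than $m^*$ poles. For any sequence of incomplete Pad\'e approximants of type $(n,m,m^*)$,
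\begin{equation}\label{count}
\sum_{a\ne0}\max\{\lambda(a)-\nu(a),0\}\le m-m^*.
\end{equation}
\end{thm}

\begin{proof}
Suppose first that $B_n\equiv0$ for all large $n$. Then $R_{n,m}$ is eventually a fixed rational function, which equals $f$ by b.2). Its denominator in lowest terms has degree at least $m^*$ and divides $Q_n$, and \eqref{count} follows. From now on, $b_n\neq0$ for infinitely many $n$.

Let $\mathcal{A}$ be the finite set of points $a\neq0$ with $\lambda(a)>\nu(a)$. It suffices to find one sequence of indices $k\to\infty$, with $b_k\neq0$, along which \eqref{control} can be arranged for every $a\in\mathcal{A}$, with $\nu=\nu(a)$. Indeed, along a subsequence $B_k/b_k$ tends to a nonzero polynomial of degree at most $m-m^*$, and Lemma \ref{vanishing} gives \eqref{count}. The circles will always be those of Lemma \ref{circles}, so the first condition in \eqref{control} will hold.

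\smallskip
\emph{Step 1. Two simple situations.} In both, $t>0$ is independent of $k$ and $r$ is small.

(I) Suppose that $|a|<\min\{t,R_m^*(f)\}$ and $b_jt^j\le b_kt^k$ for $j\ge k$. On $\gamma$ we have $b_j|z|^j\le b_k|z|^k(|z|/t)^{j-k}$ for these $j$. By Lemma \ref{circles}, the series $\sum_{j\ge k}(R_{j+1,m}-R_{j,m})$ converges uniformly on $\gamma$ and is $O(b_k|z|^k)$. Its sum is $f-R_{k,m}$, so we may take $h=f$.

(II) Suppose that $|a|>t$ and $b_jt^j\le b_kt^k$ for $m\le j\le k$. In the same way, $R_{k,m}-R_{m,m}=O(b_k|z|^k)$ on $\gamma$. Also $b_kt^k\ge c$ for large $k$, so that $|R_{m,m}|\le C(1+k)^{2m}\le Cb_k|z|^k$ on $\gamma$. We may take $h=0$.

If $R_m^*(f)=\infty$, take $t$ larger than every $|a|$, $a\in\mathcal{A}$. Then $b_jt^j\to0$, and (I) holds for infinitely many $k$ with $b_k\neq0$. If $R_m^*(f)=0$, take $t$ smaller than every $|a|$. Then $b_jt^j$ is unbounded, and (II) holds for infinitely many $k$ with $b_k\ne0$. In the remaining case we rescale the variable so that $R_m^*(f)=1$.

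\smallskip
\emph{Step 2. Choice of the indices.} For $a\in\mathcal{A}$ with $|a|=1$, the number $\nu(a)$ is finite. Let $q_a$ be the product of $(z-a)^{\nu(a)}$ and the monic polynomial whose zeros are the poles of $f$ in the unit disk. Then $g_a=q_af$ is holomorphic in the unit disk and regular at $a$. Put $W_a=\{pg_a:\deg p\le m\}$, with the norm $|pg_a|=\|p\|$. Fix $\eta>0$ so small that:
\begin{itemize}
\item Proposition \ref{key} applies to these spaces with $\kappa=4\eta$;
\item $f$ has no pole in $e^{-3\eta}\le|z|<1$;
\item $\big|\log|a|\big|>\eta$ for the points of $\mathcal{A}$ off the unit circle.
\end{itemize}

Since $\limsup b_n^{1/n}=1$, there are infinitely many $N$ such that $b_n\ge e^{-\eta N/2}$ for some $n\in[2N,3N]$. For such an $N$, take the integer $x$ of Proposition \ref{key}, and choose $k$ so that
\[
E:=\max_{j\ge m}b_je^{-\eta|j-x|}=b_ke^{-\eta|k-x|}.
\]
Then $E\ge e^{-3\eta N/2}$. Any fixed $j$ contributes only $O(e^{-2\eta N})$ to the maximum, so $k\to\infty$ with $N$. We have
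\begin{equation}\label{peak}
b_j\le Ee^{\eta|j-x|}\le b_ke^{\eta|j-k|},\qquad j\ge m.
\end{equation}
Thus (I), with $t=e^{-\eta}$, covers the points of $\mathcal{A}$ inside the unit circle, and (II), with $t=e^\eta$, covers those outside. It remains to treat $a\in\mathcal{A}$ with $|a|=1$. Write $q=q_a$ and $g=g_a$.

\smallskip
\emph{Step 3. A bound for $Q_xg$.} Apply Lemma \ref{circles} with center $0$, both indices equal to $x$, and radii in $[e^{2\eta},e^{3\eta}]$. On the resulting circle, \eqref{peak} gives $b_j|z|^j\le E|z|^xe^{-\eta(x-j)}$ for $j<x$, and $E|z|^x\ge e^{\eta x}$. As in (II), it follows that $|R_{x,m}|\le CE|z|^x$ there. Cauchy's estimates yield
\begin{equation}\label{coefP}
|[qP_x]_n|\le CEe^{3\eta|n-x|},\qquad n\ge0.
\end{equation}
Now use radii in $[e^{-3\eta},e^{-2\eta}]$. As in (I), $|f-R_{x,m}|\le CE|z|^x$ on the resulting circle. The function $Q_xg-qP_x=qQ_x(f-R_{x,m})$ is holomorphic in the unit disk, so its coefficients also obey the bound in \eqref{coefP}. Since $\kappa=4\eta$, we obtain
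\begin{equation}\label{Qg}
\|Q_xg\|_x\le CE.
\end{equation}

\smallskip
\emph{Step 4. Removal of the zeros near $a$.} Fix $0<r\le1/(4C_0)$ so small that the disk $|z-a|\le2r$ lies in the annulus $\big|\log|z|\big|\le\eta/2$ and contains no zero of $q$ except possibly $a$. Let $\gamma$ be the circle of Lemma \ref{circles} for the center $a$, the radii $[r,2r]$, and the indices $k,x$. Factor $Q_x=Q^{\rm in}Q^{\rm out}$, where $Q^{\rm in}$ is monic and carries the zeros inside $\gamma$. Both factors have bounded coefficients.

If $|b-a|\le2r$, then \eqref{keyineq} implies
\[
\|v\|_x\le2C_0\|(z-b)v\|_x+2e^{-2\eta N}|v|,\qquad v\in W_a.
\]
Start from $w=Q^{\rm out}g$ and apply this once for each zero of $Q^{\rm in}$. By \eqref{Qg},
\begin{equation}\label{wbound}
\|w\|_x\le C\|Q_xg\|_x+Ce^{-2\eta N}\le CE.
\end{equation}
Let $S=\sum_{n<x}[w]_nz^n$. Since $Q^{\rm in}w=qP_x+O(z^{x+1})$, we have
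\[
Q^{\rm in}S-qP_x=z^xY,
\]
where $Y$ is a polynomial of degree at most $\max\{m,\deg q\}$. Its coefficients involve only $[w]_n$ for $x-m\le n<x$ and $[qP_x]_n$ for $x\le n\le x+\deg q$. So $\|Y\|\le CE$, by \eqref{coefP} and \eqref{wbound}.

Put $h=S/(qQ^{\rm out})$. Then $(z-a)^{\nu(a)}h$ is holomorphic on and inside $\gamma$. On $\gamma$ we have $|qQ_x|\ge c$, and therefore
\[
|R_{x,m}-h|=\frac{|z^xY|}{|qQ_x|}\le CE|z|^x=Cb_ke^{-\eta|k-x|}|z|^x\le Cb_k|z|^k.
\]
Finally, for $j$ between $x$ and $k$, \eqref{peak} gives $b_j\le Ee^{\eta|j-x|}=b_ke^{-\eta|j-k|}$. Hence $b_j|z|^j\le b_k|z|^ke^{-\eta|j-k|/2}$ on $\gamma$, and Lemma \ref{circles} shows that $|R_{k,m}-R_{x,m}|\le Cb_k|z|^k$ there. This establishes \eqref{control} and completes the proof.
\end{proof}

For $m^*=m$ we obtain Gonchar's Conjecture.

\begin{cor}\label{gonchar}
Let $f$ be a formal power series, and suppose that $\lambda\ge1$ poles of $\pi_{n,m}$ tend to $a\ne0$ as $n\to\infty$. Then $R_{m-\lambda}(f)\ge|a|$, and $a$ is a singular point of the meromorphic continuation of $f$ to $|z|<|a|$. If this singularity is a pole, its order is at least $\lambda$.
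\end{cor}

\begin{proof}
If $f$ is rational with fewer than $m$ poles, then $\pi_{n,m}=f$ for large $n$ and the claim is clear. Otherwise, Theorem \ref{spurious} gives $\nu(a)\ge\lambda(a)\ge\lambda$. Thus $|a|\le R_m^*(f)$, and $a$ is either a pole of order at least $\lambda$ or a nonpolar singularity. By Lemma \ref{known}, the poles of $f$ in $|z|<|a|$ attract zeros of $Q_n$ according to their order, so there are at most $m-\lambda$ of them.
\end{proof}

\section{Simultaneous approximation}\label{simultaneous}

In this section $m=|\bm|$ and $Q_n=Q_{n,\bm}$, and $\lambda(a)$ refers to these denominators. Each $R_{n,\bm,k}$ is an incomplete Pad\'e approximant of type $(n,m,m_k)$ of $f_k$. This defines $R_m^*(f_k)$, $D_m^*(f_k)$, and the function $\nu_k$ associated with $f_k$. We begin with what can be said when nothing is assumed about some of the zeros.

\begin{cor}\label{components}
If $f_k$ is not a rational function with fewer than $m_k$ poles, then
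\[
\sum_{a\ne0}\max\{\lambda(a)-\nu_k(a),0\}\le|\bm|-m_k.
\]
If, moreover, $\sum_{a\ne0}\lambda(a)>|\bm|-m_k$, then $0<R_0(f_k)<\infty$, and some point $a$ with $\lambda(a)\ge1$ is a singular point of $f_k$ on its circle of convergence.
\end{cor}

\begin{proof}
The inequality is \eqref{count}. Under the additional assumption there is a point $a$ with $\lambda(a)\ge1$ and $\nu_k(a)\ge1$. By Lemma \ref{known}, $0<R_0(f_k)\le|a|\le R^*_m(f_k)$. If $R_0(f_k)=R_m^*(f_k)$, this point serves. Otherwise the circle of convergence contains a pole, and that pole attracts zeros by Lemma \ref{known}.
\end{proof}

From now on we assume that $\bff$ is polynomially independent and that, with a suitable normalization,
\begin{equation}\label{hyp}
\lim_{n\to\infty}Q_n=Q\not\equiv0,\qquad Q_n(0)\ne0\ \text{ for large }n.
\end{equation}
This is weaker than \eqref{allconv}, since some zeros may tend to $0$ or $\infty$. Under \eqref{allconv}, uniqueness of the denominators implies polynomial independence \cite[Lemma 3.2]{CCL2}.

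By a.1) and a.2), $[Q_nw]_n=0$ for all $w\in V$. For large $n_0$, the sequences $(y_n)_{n\ge n_0-m}$ that solve the recurrence
\begin{equation}\label{rec}
[Q_ny]_n=0,\qquad n\ge n_0,
\end{equation}
form a space of dimension $m$, parametrized by their first $m$ terms. By polynomial independence, they are exactly the tails of the coefficient sequences of the elements of $V$. The following lemma is a form of Perron's theorem \cite{Per}.

\begin{lem}\label{perron}
Let $r>0$ be such that $Q$ has no zero on $|z|=r$, and let $n_0$ be large. Give the sequences $(y_n)_{n\ge n_0-m}$ and $(v_n)_{n\ge n_0}$ the norms $\sup|y_n|r^n$ and $\sup|v_n|r^n$. Between the resulting Banach spaces, the operator $Ly=([Q_ny]_n)_{n\ge n_0}$ has a bounded right inverse. The dimension of its kernel is $m$ minus the number of zeros of $Q$ in $|z|<r$.
\end{lem}

\begin{proof}
Replace $Q_n$ by $Q$. Up to a constant factor, the operator is then a composition of $m$ maps. There is one map $(y_n)\mapsto(y_{n-1}-by_n)$ for each zero $b$ of $Q$, and each of the other $m-\deg Q$ maps deletes the first term. If $|b|<r$, the map is bijective, with inverse $y_{n-1}=\sum_{i\ge0}b^iv_{n+i}$. If $|b|>r$, solving forward shows that it is onto, with kernel spanned by $(b^{-n})$. A deletion is also onto with one-dimensional kernel.

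So the lemma holds for constant coefficients, with a right inverse whose norm does not depend on $n_0$. The operator $L$ differs from this one by at most $C\sup_{n\ge n_0}\|Q_n-Q\|$ in norm. Surjectivity and the Fredholm index are stable under small perturbations, and the result follows.
\end{proof}

For $\rho>0$, put
\[
V_\rho=\{w\in V:R_0(w)\ge\rho\},\qquad V_\rho^+=\{w\in V:R_0(w)>\rho\}.
\]
Lemma \ref{perron}, applied with $r$ close to $\rho$ on either side, shows that $\dim V_\rho/V_\rho^+$ is the number of zeros of $Q$ on $|z|=\rho$. We can now state our main result, in which $\|\cdot\|_K$ denotes the sup norm on $K$.

\begin{thm}\label{main}
Let $\bff$ be polynomially independent with respect to $\bm$, and assume \eqref{hyp}.
\begin{itemize}
\item[i)] Every zero $\xi\neq0$ of $Q$ is a system singularity. More precisely, let $Z$ be a set of zeros of $Q$ on a circle $|z|=\rho>0$. The elements of $V_\rho$ that are regular at all the points of $Z$ form a subspace whose codimension in $V_\rho$ is at least the sum of the multiplicities of these zeros.

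\item[ii)] For every $\xi\ne0$ and $s\ge1$,
\begin{equation}\label{pointrate}
\limsup_{n\to\infty}\ \max_{0\le j<s}|Q_n^{(j)}(\xi)|^{1/n}=\frac{|\xi|}{\rho_s(\xi)}.
\end{equation}

\item[iii)] For each $k$, the radius $R^*_m(f_k)$ is the supremum of the $r\geq0$ such that $f_k$ continues meromorphically to $|z|<r$ and each of its poles $\xi$ there, of order $s$, satisfies $\rho_s(\xi)\ge r$. If $K\subset D_m^*(f_k)$ is compact and contains no zero of $Q$, then
\begin{equation}\label{funrate}
\limsup_{n\to\infty}\|f_k-R_{n,\bm,k}\|_K^{1/n}\le\frac{\|z\|_K}{R_m^*(f_k)},
\end{equation}
with equality if $K$ has no isolated points.
\end{itemize}
\end{thm}

\begin{proof}
i) We may assume that $\rho=1$. Write $Q=q_1q_2q_3$, where $q_1$ carries the zeros in $Z$, $q_2$ the other zeros on the unit circle, and $q_3$ the rest. Let $W$ be the subspace in question. It contains $V_1^+$; let $W'$ be a complement of $V_1^+$ in $W$. Since $\dim V_1/V_1^+=\deg q_1+\deg q_2$, we must show that $\dim W'\le\ell:=\deg q_2$. Suppose that $\dim W'>\ell$, and fix a norm $|\cdot|$ on $V$.

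Apply Proposition \ref{key} at the points of $Z$ to the span of the series $z^jw$, $0\le j\le m$, $w\in W$. Take $\kappa$ so small that $q_3$ has no zero in $e^{-\kappa}\le|z|\le e^\kappa$. For each large $N$ we get an integer $x\in[2N,3N]$. By our supposition there is $w\in W'$, depending on $N$, with
\[
|w|=1,\qquad[w]_x=\dots=[w]_{x+\ell-1}=0.
\]
Use Lemma \ref{elementary} b), then \eqref{keyineq} once for each zero of $q_1$, and then Lemma \ref{elementary} a). This gives
\[
\|w\|_x\le C\|q_2w\|_x\le C\|q_1q_2w\|_x+Ce^{-\kappa N/2}\le C\|Qw\|_x+Ce^{-\kappa N/2}.
\]
For $n\ge N$ we have $[Qw]_n=[(Q-Q_n)w]_n$. For $n<N$ we have $|[Qw]_n|\le Ce^{\kappa N/4}$ and $x-n>N$. Therefore
\[
\|Qw\|_x\le C\sup_{n\ge N}\|Q-Q_n\|\,\|w\|_x+Ce^{-\kappa N/2}.
\]
The supremum tends to zero, so for large $N$
\begin{equation}\label{small}
\|w\|_x\le Ce^{-\kappa N/2}.
\end{equation}

We show that this forces $w$ to be close to $V_1^+$. Fix $r=e^{\kappa/12}$ and a corresponding $n_0$ in Lemma \ref{perron}. Let $y_n=[w]_n$ for $n\le x$ and $y_n=0$ for $n>x$. The terms of $Ly$ vanish except for $x<n\le x+m$, where they are $O(\|w\|_x)$. By Lemma \ref{perron} and \eqref{small}, there is $\tilde y$ with $L\tilde y=Ly$ and
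\[
\sup_n|\tilde y_n|r^n\le Cr^x\|w\|_x\le Ce^{-\kappa N/4}.
\]
The sequence $y-\tilde y$ solves \eqref{rec} and is $O(r^{-n})$, so it is the tail of some $w^+\in V_1^+$. For $n_0-m\le n<n_0$ we have $[w-w^+]_n=\tilde y_n$, and these $m$ coefficients determine an element of $V$. Hence $|w-w^+|\to0$ as $N\to\infty$. This is impossible, because the unit sphere of $W'$ is at positive distance from $V_1^+$.

\smallskip
ii) Let $\theta\le1$ be the left side of \eqref{pointrate}, and put $e_i=(z-\xi)^{-i}$. Expanding $Q_n$ about $\xi$ gives, for $l\ge m$,
\begin{equation}\label{triangular}
[Q_ne_i]_l=\sum_{j<i}\frac{Q_n^{(j)}(\xi)}{j!}[e_{i-j}]_l,\qquad [e_i]_l=(-1)^i\binom{l+i-1}{i-1}\xi^{-l-i}.
\end{equation}
For $l=n$ and $i=1,\dots,s$ this is a triangular system. After multiplication by $\xi^n$, its matrix has constant diagonal and entries of polynomial growth in $n$. Consequently,
\begin{equation}\label{theta}
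\limsup_{n\to\infty}\max_{1\le i\le s}|[Q_ne_i]_n|^{1/n}=\theta/|\xi|.
\end{equation}

If $|\xi|<r<\rho_s(\xi)$, then by taking linear combinations we find elements $e_i+g_i\in V$, $i\le s$, with $R_0(g_i)>r$. Thus $[Q_ne_i]_n=-[Q_ng_i]_n=O(r^{-n})$, and $\theta\le|\xi|/r$. This proves $\theta\le|\xi|/\rho_s(\xi)$.

Conversely, let $|\xi|<r<|\xi|/\theta$, with no zero of $Q$ on $|z|=r$. By \eqref{theta} and Lemma \ref{perron}, for each $i\le s$ there is a sequence $y$ with $y_n=O(r^{-n})$ and $[Q_ny]_n=-[Q_ne_i]_n$ for $n\ge n_0$. Then $e_i+y$ solves \eqref{rec}, so it differs from an element of $V$ by a polynomial. Hence $\rho_s(\xi)\ge r$, and \eqref{pointrate} follows.

\smallskip
iii) Write $f=f_k$, $R_{n,m}=R_{n,\bm,k}$, and $R^*=R_m^*(f_k)$, and use the notation of \eqref{tele}. The present normalization of $Q_n$ differs from \eqref{normal} by factors bounded above and below, so it gives the same $R^*$.

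On a compact set $K$ as in the statement, $|Q_n|\ge c$ for large $n$. By \eqref{tele}, $R_{n,m}$ converges locally uniformly in $D_m^*(f)$ away from the zeros of $Q$, and by Lemma \ref{known} the limit is $f$. Summing \eqref{tele} from $n$ onward gives \eqref{funrate}.

If $K$ has no isolated points, then for each $0<t<\|z\|_K$ it contains $m+1$ distinct points $z_i$ with $|z_i|>t$. Hence
\[
b_n\le C\max_i|B_n(z_i)|\le Ct^{-n}\big(\|f-R_{n,m}\|_K+\|f-R_{n+1,m}\|_K\big).
\]
Taking $n$th roots and letting $t\to\|z\|_K$, we get equality in \eqref{funrate}.

It remains to identify $R^*$. Let $\xi\in D^*_m(f)$ be a pole of $f$ of order $s$. Apply \eqref{funrate} on a small circle $|z-\xi|=\varepsilon$. By the maximum principle, the holomorphic function $(z-\xi)^s(Q_nf-P_n)$ is $O(((|\xi|+\varepsilon)/r)^n)$ inside that circle, for every $r<R^*$. Its first $s$ Taylor coefficients at $\xi$ are those of $Q_n\cdot(z-\xi)^sf$, and $(z-\xi)^sf$ does not vanish at $\xi$. So $Q_n^{(j)}(\xi)$, $j<s$, obey the same bound, and ii) gives $\rho_s(\xi)\ge R^*$. Thus $r=R^*$ has the property stated in iii).

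Conversely, suppose that $r>0$ has that property, and let $0<t<r$ with no pole of $f$ on $|z|=t$. Write $f$ as the sum of its principal parts in $|z|<t$ and a series with radius of convergence greater than $t$. By ii) and \eqref{triangular}, $[Q_nf]_l$ and $[Q_{n+1}f]_l$ are $O(t^{-n})$ for $n<l\le n+m+1$. The middle expression in \eqref{tele} then shows that $b_n=O(t^{-n})$. Hence $R^*\ge r$.
\end{proof}

Part i) proves L\'opez Lagomasino's Conjecture. It also answers the question on Poincar\'e recurrences raised in \cite[Section 1.1]{LZ2}.

\begin{cor}\label{poincare}
Let $\alpha_n(z)=1+\alpha_{n,1}z+\dots+\alpha_{n,m}z^m$, with $\alpha_{n,m}\ne0$, converge to $\alpha(z)=\prod_{j=1}^m(1-z/\zeta_j)$. The recurrence
\[
y_n+\alpha_{n,1}y_{n-1}+\dots+\alpha_{n,m}y_{n-m}=0,\qquad n\ge m,
\]
has a fundamental system of solutions whose generating functions $w_1,\dots,w_m$ satisfy $R_0(w_j)=|\zeta_j|$, with $w_j$ singular at every zero of $\alpha$ of modulus $|\zeta_j|$.
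\end{cor}

\begin{proof}
Let $\bff$ be any fundamental system, $\bm=(1,\dots,1)$, and $Q_n=\alpha_n$. The system is polynomially independent because $\alpha_{n,m}\neq0$. Let $\rho$ be one of the moduli $|\zeta_j|$. By Theorem \ref{main}, the elements of $V_\rho$ that are regular at some zero of $\alpha$ of modulus $\rho$ lie in finitely many proper subspaces. Choose a basis of $V_\rho$ modulo $V_\rho^+$ outside them, and collect these bases over all $\rho$.
\end{proof}

Let us compare Theorem \ref{main} with the earlier results. Under \eqref{allconv}, with monic denominators, $\|Q_n-Q\|$ is comparable to the largest of the numbers $|Q_n^{(j)}(\xi)|$, where $\xi$ runs over the zeros of $Q$ and $j<\lambda(\xi)$. So \eqref{pointrate} contains \eqref{ratecc} and the inverse part of the theorem of \cite{CCL2}, but it applies at each point separately, however slowly the other zeros converge. The inequality $\le$ in \eqref{pointrate} does not need convergence and was known \cite{CCL2,LZ1}. The left side of \eqref{pointrate} is less than one exactly when at least $s$ zeros tend to $\xi$ geometrically. Hence, under the hypotheses of Theorem \ref{main}, the number of such zeros is the order of $\xi$ as a system pole.

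The hypotheses of \cite[Theorem 4.4]{CCL1} imply \eqref{allconv} with a geometric rate. Part iii) retains the exact rate for the approximants when the geometric rate is lost. That theorem does not ask for polynomial independence, but we used independence only to identify $V$ with the solutions of \eqref{rec}. Under \eqref{allconv} alone, Theorem \ref{main} holds with the same proof if $V$ is taken to be that solution space, modulo polynomials. In this form it contains \cite[Theorem 4.4]{CCL1}: the bound given there for the denominators follows from ii) and the inequality $\rho_s(\xi)\ge R_m^*(f_k)$ in iii).

\section{Examples}\label{examples}

\subsection{On a single convergent zero}

Statements C1) and C2) of \cite{LZ1} concern systems whose reduced denominators are unique for large $n$. The first says that a point $\xi\neq0$ attracting zeros geometrically is a system pole. The second says that a point $\xi\neq0$ attracting a zero at any speed is a system singularity. Both hold under the hypotheses of Theorem \ref{main}, and C2) holds for $d=1$ by Corollary \ref{gonchar}. In general both are false.

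Take $\bm=(1,1)$ and
\[
f_1(z)=(1+z)e^{z^2},\qquad f_2(z)=(1+z)e^{-z^2}.
\]
The vectors of coefficients of orders $2j$ and $2j+1$ both equal $v_j=(1,(-1)^j)/j!$, and $v_{j-1},v_j$ are linearly independent. For $Q_n=c_0+c_1z+c_2z^2$, the defining equations are
\[
\begin{array}{ll}
(c_0+c_1)v_j+c_2v_{j-1}=0,&\quad n=2j+1,\\[2pt]
c_0v_j+(c_1+c_2)v_{j-1}=0,&\quad n=2j.
\end{array}
\]
Up to a constant factor, $Q_n=1-z$ for odd $n$ and $Q_n=z(1-z)$ for even $n$. The vector of numerators at $z=1$ is $v_j$ or $v_{j-1}$, respectively, so the factor $1-z$ never cancels. Thus the reduced monic denominator is unique and equals $z-1$ for every $n\ge2$. Yet every element of $V$ is entire. Hypothesis \eqref{hyp} fails because the second zero alternates between $0$ and $\infty$.

\subsection{On the bound $|\bm|-m_k$}

For every multi-index, the threshold $|\bm|-\max_km_k$ in Corollary \ref{components} is attained by a system of entire functions. Put $M=\max_km_k$ and $\omega=e^{2\pi i/(M+1)}$. Let $p$ be any polynomial of degree $|\bm|-M$ with $p(0)\ne0$. Define the polynomial $\Pi$ and the entire functions $f_k$ by
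\[
\Pi(z^{M+1})=\prod_{j=0}^Mp(\omega^jz),\qquad f_k(z)=\frac{\Pi(z^{M+1})}{p(z)}\,e^{kz^{M+1}},\quad k=1,\dots,d.
\]
Given $n$, choose $l\in\{0,\dots,M\}$ with $l\equiv n+1\pmod{M+1}$. The series $z^lpf_k$ contains only powers congruent to $n+1$, so its coefficients of orders $n-M+1,\dots,n$ vanish. Hence $Q_n=z^lp$ is an admissible denominator, and $\sum_{a\neq0}\lambda(a)=|\bm|-M$, while $\nu_k\equiv0$.

The zeros of $p$ are true poles of the approximants. Indeed, the numerators are $z^l$ times Taylor sections of $\Pi(u)e^{ku}$, evaluated at $u=z^{M+1}$. At a zero $u$ of $\Pi$, the section of degree $j$ equals minus the remainder. As $j\to\infty$, this remainder is asymptotic to a nonzero multiple of $(ku)^j/(j-\deg\Pi+1)!$, so it does not vanish for large $j$.

\subsection{On multiple zeros of the limit}

Take $\bm=(1,1)$ and
\[
f_1(z)=\frac1{1-z},\qquad f_2(z)=\log(1-z),
\]
a variant of an example in \cite{LZ1}. For $n\ge3$,
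\[
Q_n(z)=(1-z)\Big(1-\frac{n-2}{n}\,z\Big)\longrightarrow(1-z)^2.
\]
The convergence is not geometric and the limit has a double zero, so the theorems of \cite{CCL1}, \cite{CCL2}, and \cite{LZ2} do not apply. In agreement with Theorem \ref{main}, no nonzero element of $V$ is regular at $1$, so the codimension in i) is $2$. In ii) we have $\rho_1(1)=\infty$ and $\rho_2(1)=1$.

Here $1$ is a pole of $f_1$ and a double zero of $Q$, but it is a system pole of order one only. The conjecture in \cite{Lop} has a second assertion, which would equate this order with the multiplicity. Taken literally, that assertion is therefore false. Parts i) and ii) of Theorem \ref{main} give the correct relation.

\end{document}
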